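# The quantum Teichmüller bundle: Deligne–Mumford extension, Chern character and non-flatness

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $S$ be an oriented surface of genus $g$ with $n\ge1$ punctures and $\chi(S)<0$. Put $d=3g-3+n$. Let $\Gamma$ be the pure mapping class group and $\mathcal T=\mathcal T(S)$ the Teichmüller space of cusped hyperbolic metrics. Fix an odd integer $N\ge3$ and a primitive $N$-th root of unity $q$.

By Bonahon and Liu [BL], a point of $\mathcal T$ and weights $w\in(\mathbb Z/N)^n$ determine an irreducible representation of the quantum Teichmüller space, of dimension $r=N^d$. These representations form a projective bundle on the orbifold $\mathcal M_{g,n}$. Equivalently, they form a bundle $A_{S,w}$ of $r\times r$ matrix algebras.

Roger's paper [R2] is motivated by two problems.

1. Does this bundle extend to the augmented Teichmüller space and to the Deligne–Mumford compactification?
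2. Does it give a modular functor, that is, finite-dimensional representations of mapping class groups that are natural under pinching?

We show that the bundle extends, and that it is not the bundle of any modular functor. The second answer comes from a closed formula for all its rational characteristic classes.

### Previous results

Roger [R1] proved that the representations split in the limit along a pinching family. He announced an extension theorem in [R2], but to my knowledge it has not appeared.

The modular functor results of Teschner and of Schrader–Shapiro concern infinite-dimensional representations or generic $q$. At roots of unity, the operators of Bonahon–Liu, Baseilhac–Benedetti and Ishibashi depend on a classical parameter. The issue in Problem 2 is whether a change of frame can remove that dependence.

Marian–Oprea–Pandharipande–Pixton–Zvonkine computed the Chern characters of Verlinde bundles. Funar–Kashaev computed the central extension in infinite-dimensional quantum Teichmüller theory. I know of no earlier computation of the characteristic classes of $A_{S,w}$. This account of the literature is from memory.

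### New results

Write $S_\gamma=S\smallsetminus\gamma$ for a multicurve $\gamma$. The closure of its stratum in the augmented Teichmüller space $\overline{\mathcal T}(S)$ is $\overline{\mathcal T}(S_\gamma)$.

**Theorem A (extension and factorization).**

1. $A_{S,w}$ extends to a $\Gamma$-equivariant bundle of matrix algebras $\bar A_{S,w}$ on $\overline{\mathcal T}(S)$.
2. Let $\gamma$ have components $\gamma_1,\dots,\gamma_l$. Over $\overline{\mathcal T}(S_\gamma)$ there are canonical orthogonal idempotents $\varepsilon_{\gamma,a}$, for $a\in(\mathbb Z/N)^l$, with sum $1$, and canonical isomorphisms
$$\varepsilon_{\gamma,a}\,\bar A_{S,w}\,\varepsilon_{\gamma,a}\cong\bar A_{S_\gamma,(w,a,a)}.$$
Both punctures created by $\gamma_i$ receive weight $a_i$. These data are equivariant and compatible with further pinching.
3. For a single curve $\gamma$, the Dehn twist acts on the fibres over $\overline{\mathcal T}(S_\gamma)$ by conjugation with $\sum_a q^{\pm a^2/8}\varepsilon_{\gamma,a}$. Here $1/8$ is taken modulo $N$, and the sign depends only on the handedness of the twist.
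4. $A_{S,w}$ extends to a continuous bundle on the orbifold $\overline{\mathcal M}_{g,n}$. These extensions satisfy the rule in (2) under the gluing maps.

By (3), $\bar A_{S,w}$ does not descend as it stands. Part (4) requires a correction along the boundary.

A bundle $A$ of $r\times r$ matrix algebras is locally $\operatorname{End}E$, and $V(A)=E^{\otimes r}\otimes(\det E)^{-1}$ is a globally defined vector bundle. Define
$$\widetilde{\operatorname{ch}}(A)=\operatorname{ch}(V(A))^{1/r},$$
with constant term $r$. If $E$ exists globally, this is $\operatorname{ch}(E)e^{-c_1(E)/r}$. Its components generate all rational characteristic classes of projective bundles.

**Theorem B (Chern character).** Let $u_1,\dots,u_d$ be the Chern roots of the tangent bundle of $\mathcal M_{g,n}$. For all $q$ and $w$, in $H^*(\mathcal M_{g,n};\mathbb Q)$,
$$\boxed{\ \widetilde{\operatorname{ch}}(A_{S,w})=\prod_{i=1}^d\frac{\sinh(u_i/2)}{\sinh(u_i/2N)}
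=N^d\exp\sum_{k\ge1}\frac{B_{2k}\,(1-N^{-2k})}{2k\,(2k)!}\,\kappa_{2k}.\ }$$
Here $B_{2k}$ are the Bernoulli numbers and $\kappa_j$ the Arbarello–Cornalba kappa classes.

**Theorem C (no modular functor).** Let $g\ge3$ and let $\Gamma'\subset\Gamma$ have finite index. Then $A_{S,w}$ is not $\Gamma'$-equivariantly isomorphic, even topologically, to the flat bundle of any homomorphism $\Gamma'\to PGL_r(\mathbb C)$.

The method also applies to the Bonahon–Liu intertwiner $\Lambda$ of a pseudo-Anosov map, taken at the complete hyperbolic structure of its mapping torus. The volume conjecture of Bonahon–Wong–Yang [BWY], known in special families, predicts the growth of $\operatorname{Tr}\Lambda$.

**Theorem D (non-vanishing).** For every pseudo-Anosov $\varphi\in\Gamma$ there is a $p_0$ such that $\operatorname{Tr}\Lambda\ne0$ whenever $N$ is a power of a prime $p\ge p_0$, for all $q$ and $w$.

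The idea behind B and D is that a root of unity of $p$-power order becomes $1$ in characteristic $p$. There the quantum algebra becomes a Frobenius push-forward. This principle goes back to Lusztig's quantum Frobenius. Using Frobenius to prove topological statements follows Quillen [Q], and the filtration in §4.3 is the one used by Pink–Rössler [PR].

## 2. The bundle

Ideal triangulations may contain self-folded triangles. For a triangulation $\lambda$, the lattice $\mathbb Z^\lambda$ carries a skew form. Each triangle with cyclically ordered sides $e_1,e_2,e_3$ contributes $\langle e_{i+1},e_i\rangle=1$.

For a closed curve $\beta$, let $c_\beta\in\mathbb Z^\lambda$ be its vector of intersection numbers with the edges. Let $c_j$ be the vector of a loop around the $j$-th puncture. We use the following fact from [BL].

**(F)** Over $\mathbb Z[\frac12]$, the $c_j$ form a basis of the kernel of the form. The induced form on the quotient, of rank $2d$, is unimodular.

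Shear coordinates identify $\mathcal T$ with $\{x\in\mathbb R_{>0}^\lambda: x^{c_j}=1\text{ for all }j\}$.

Suppose $\lambda'$ is obtained by flipping $e$ to $e'$. Let $(e,s_1,s_2)$ and $(e,s_3,s_4)$ be the triangles adjacent to $e$. Some of the $s_i$ may coincide in $S$. Measuring in a lift of the square to $\mathbb H^2$, our convention is
$$x_e=\sinh^2\tfrac12\operatorname{dist}(s_2,s_4),\qquad x_e^{-1}=\sinh^2\tfrac12\operatorname{dist}(s_1,s_3).\tag{1}$$

Define $\mu_0,\mu_\infty:\mathbb Z^{\lambda'}\to\mathbb Z^\lambda$ by keeping the coordinates at common edges and setting
$$(\mu_0v)_e=v_{s_2}+v_{s_4}-v_{e'},\qquad(\mu_\infty v)_e=v_{s_1}+v_{s_3}-v_{e'}.$$
Put $k=k(v)=v_{s_1}+v_{s_3}-v_{s_2}-v_{s_4}=\langle\mu_0v,e\rangle$.

The Chekhov–Fock algebra $\mathcal X^q_\lambda$ has basis $X^v$, $v\in\mathbb Z^\lambda$, with $X^uX^v=q^{\langle u,v\rangle}X^{u+v}$. Define $P_k$ for all $k\in\mathbb Z$ by $P_0=1$ and $P_k(q;X)=(1+q^{2k-1}X)P_{k-1}(q;X)$. The quantum flip is
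$$X^v\longmapsto P_k(q;X^e)\,X^{\mu_0v}=P_k(q^{-1};X^{-e})\,X^{\mu_\infty v}.\tag{2}$$
By Chekhov–Fock and Liu [L], this is an isomorphism of division algebras of fractions, and a composite of flips depends only on the initial and final triangulations. For $q=1$ it is the change of shear coordinates.

We have $P_N(q;X)=1+X^N$. Hence the central elements $x^v:=X^{Nv}$ transform as classical shear coordinates, and every $1+q^jX^e$ is invertible once $1+x_e$ is. The central elements $z_j:=X^{c_j}$ are preserved by flips.

Let $W_\lambda$ be the algebra with basis $U^v$, $v\in(\mathbb Z/N)^\lambda$, and the same product rule. Let $W_{\lambda,w}$ be its quotient by the relations $U^{c_j}=q^{w_j}$. By (F), $W_{\lambda,w}$ is a matrix algebra of size $N^d$. In it, $U^v$ has trace zero unless $v$ is in the span of the $c_j$.

For $m\in\mathcal T$, the substitution $U^v=x(m)^{-v/N}X^v$, with positive roots, identifies $\mathcal X_\lambda^q/(X^{Ne}-x_e(m))_{e\in\lambda}$ with $W_\lambda$. Formula (2) becomes the isomorphism $F_{\lambda\lambda'}(m):W_{\lambda'}\to W_\lambda$ given by
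$$U^v\longmapsto\frac{P_k(q;x_e^{1/N}U^e)}{(1+x_e)^{k/N}}\,U^{\mu_0v}
=\frac{P_k(q^{-1};x_e^{-1/N}U^{-e})}{(1+x_e^{-1})^{k/N}}\,U^{\mu_\infty v}.\tag{3}$$

The bundle $A_{S,w}$ is obtained by identifying the trivial bundles $\mathcal T\times W_{\lambda,w}$ through these maps. A mapping class $\varphi$ acts by the relabelling $W_\lambda\to W_{\varphi\lambda}$. For disconnected surfaces we take tensor products.

## 3. Proof of Theorem A

### 3.1 Pinching

Put a multicurve $\gamma$ in normal position with respect to $\lambda$. It cuts each triangle into one central piece and some strips. The edge segments between consecutive central pieces form stacks of parallel arcs. These stacks are the edges of Roger's induced triangulation $\lambda_\gamma$ of $S_\gamma$.

Define $\theta:\mathbb Z^{\lambda_\gamma}\to\mathbb Z^\lambda$ by letting $\theta(f)$ be the sum of the edges met by a path across the stack $f$. We use two results of Roger ([R1, Propositions 6 and 9], restated in [R2, §2.3]).

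- **(Ra)** The map $\theta$ preserves the skew forms.
- **(Rb)** If $m\in\mathcal T$ tends to $m_\gamma\in\mathcal T(S_\gamma)$, then $x^{\theta(f)}(m)\to x_f(m_\gamma)$.

Statement (Rb) is given there for paths. It holds for sequences too, since Fenchel–Nielsen coordinates put every convergent sequence on a convergent path.

Directly from the definition, the maps $\theta$ compose under successive pinchings. Also $\theta(c_\beta)=c_\beta$ for every curve $\beta\subset S_\gamma$, including peripheral ones. In particular, the vectors of both punctures created by $\gamma_i$ map to $c_{\gamma_i}$.

**Lemma 1.** Consider a flip as in §2, and let $\theta'$ be the map associated with $\lambda'$. The function $x_e$ extends continuously to $\overline{\mathcal T}\to[0,\infty]$. On $\mathcal T(S_\gamma)$ exactly one of the following holds.

1. A strand of $\gamma$ joins $s_2$ to $s_4$ in the square. Then $x_e=0$, $\lambda'_\gamma=\lambda_\gamma$ and $\mu_0\theta'=\theta$.
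2. A strand joins $s_1$ to $s_3$. Then $x_e=\infty$, $\lambda'_\gamma=\lambda_\gamma$ and $\mu_\infty\theta'=\theta$.
3. All strands go around corners. Then $\lambda'_\gamma$ is obtained from $\lambda_\gamma$ by flipping an edge $\bar e$ with $\theta(\bar e)=e$. Moreover $x_e=x_{\bar e}$ and $\mu_0\theta'=\theta\bar\mu_0$, where $\bar\mu_0$ belongs to the flip of $\bar e$.

*Proof.* The assertions about triangulations are the flip lemma of [R2, §1.3].

Let $m\in\mathcal T$ approach a point of the stratum. In cases 1 and 2, the distance between the two opposite sides is at most twice the length of a component of $\gamma$. It therefore tends to zero, and (1) gives the limit of $x_e$. In case 3, a segment of $e$ is adjacent to both central pieces. It forms a stack $\bar e$ by itself, and (Rb) gives the limit.

Thus $x_e$ has a limit along the dense subset $\mathcal T$ at every point of $\overline{\mathcal T}$. Since $[0,\infty]$ is a regular space, these limits define a continuous function.

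For the lattice identities, let $f$ be an edge common to $\lambda_\gamma$ and $\lambda'_\gamma$. Then $\mu_0\theta'(f)-\theta(f)$ is a multiple of $e$. Each passage of the path across $f$ in the square contributes
$$\#(\text{ends on }s_2,s_4)-\#(\text{crossings of }e\text{ for }\lambda)-\#(\text{crossings of }e'\text{ for }\lambda')$$
to its coefficient. A passage around a corner contributes $1-1=0$. A passage from $s_2$ to $s_4$ contributes $2-2=0$.

In case 1, the remaining passages are the legs of two three-legged regions. A leg ending on $s_1$ or $s_3$ crosses neither diagonal. A leg ending on $s_2$ or $s_4$ crosses exactly one. So all contributions vanish. Case 2 is symmetric.

In case 3, the remaining passages are the four legs of the central region, and they cross neither diagonal. The legs ending on $s_2$ and $s_4$ each contribute $1$. This is the identity $\mu_0\theta'(f)=\theta\bar\mu_0(f)$. On the new diagonal, both sides equal $-e$. ∎

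### 3.2 Extension and factorization

The two expressions in (3) show that the flip is continuous in $x_e\in[0,\infty]$. At $x_e=0$ and $x_e=\infty$ it is the monomial isomorphism $U^v\mapsto U^{\mu_0v}$, respectively $U^v\mapsto U^{\mu_\infty v}$.

By Lemma 1, all transition maps extend continuously to $\overline{\mathcal T}$. The cocycle identities and equivariance persist by density. This proves A(1).

By (Ra), $\Theta(U^v)=U^{\theta v}$ defines a homomorphism $W_{\lambda_\gamma}\to W_\lambda$. For a flip, Lemma 1 and (3) give
$$F_{\lambda\lambda'}(m)\circ\Theta'=\Theta\circ F_{\lambda_\gamma\lambda'_\gamma}(m),\qquad m\in\mathcal T(S_\gamma).\tag{4}$$
In case 3 of the lemma, the integers $k$ on the two sides agree by (Ra). By composition and continuity, (4) holds for all $\lambda,\lambda'$ and on the closed stratum.

Thus $\Theta$ is independent of the triangulation. So are the commuting sections $C_i=U^{c_{\gamma_i}}$, since they are images of puncture elements. Let $\varepsilon_{\gamma,a}$ be their joint spectral projector for the eigenvalues $q^{a_i}$:
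$$\varepsilon_{\gamma,a}=N^{-l}\sum_{b\in(\mathbb Z/N)^l}q^{-a\cdot b}\,U^{\sum b_ic_{\gamma_i}}.$$

**Lemma 2.** The vectors $c_{\gamma_1},\dots,c_{\gamma_l},c_1,\dots,c_n$ are linearly independent modulo every odd prime $p$, and hence modulo $N$.

*Proof.* Normal coordinates give a bijection between the following two sets:

- isotopy classes of systems of disjoint non-contractible simple closed curves, with peripheral and parallel components allowed;
- vectors in $\mathbb Z_{\ge0}^\lambda$ satisfying the triangle inequalities and having even sum in each triangle.

Suppose a combination of our vectors, with coefficients in $\{0,\dots,p-1\}$, equals $pv$. Since $p$ is odd, $v$ satisfies the triangle and parity conditions. The corresponding curve system therefore consists of $p$ parallel copies of another one. So every coefficient is divisible by $p$, and hence zero. ∎

Taking traces in $W_{\lambda,w}$, Lemma 2 shows that $\varepsilon_{\gamma,a}$ has rank $N^{d-l}$. The image of $\Theta$ commutes with the $C_i$. Hence $\xi\mapsto\varepsilon_{\gamma,a}\Theta(\xi)$ induces a unital homomorphism
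$$W_{\lambda_\gamma,(w,a,a)}\longrightarrow\varepsilon_{\gamma,a}W_{\lambda,w}\,\varepsilon_{\gamma,a}.$$
Both sides are matrix algebras of size $N^{d-l}$, so this is an isomorphism. Equivariance and compatibility with further pinching follow from the same properties of $\theta$. This proves A(2).

### 3.3 Dehn twists

Let $\gamma$ be a single curve. Choose an arc, with both ends at one puncture, that bounds an annulus together with $\gamma$. Complete it to a triangulation $\lambda$, and cut $S$ along the arc.

The dual trivalent graph acquires a leg ending on the boundary circle parallel to $\gamma$. Delete this leg and smooth its foot, obtaining a graph $G$. That boundary circle has only one marked point, so it is separated from $G$ by an annulus. The other side of the annulus is an edge cycle $E_0,E_1,\dots,E_\nu=E_0$ of $G$ representing $\gamma$, with the foot on $E_0$. The cycle meets a trivalent vertex of $G$, because $\gamma$ is not peripheral.

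Orient the cycle with the annulus on its left. In the dual graph of $\lambda$, the curve $\gamma$ then turns left at every vertex, except for one right turn where it passes the leg.

Slide the foot once around the cycle. This gives a sequence of flips $\lambda=\lambda_0,\dots,\lambda_\nu=\tau\lambda$, where $\tau$ is a Dehn twist about $\gamma$. The flipped edge $h_i\in\lambda_i$ is dual to the part of $E_i$ ahead of the foot.

Exactly one strand of $\gamma$ makes opposite turns at the ends of $h_i$. That is, exactly one strand joins opposite sides of its square. By Lemma 1, every one of these flips is monomial on the stratum. Also $\langle c_\gamma,h_0\rangle=2\sigma$, where the sign $\sigma=\pm1$ is fixed by our orientation choices.

The lattice map $\mathbb Z^{\lambda_{i+1}}\to\mathbb Z^{\lambda_i}$ sends the new diagonal to $-h_i$. It adds $h_i$ to each of the two sides met by that strand, twice if they are the same edge. Regard each edge of $G$ as the sum of its one or two constituent edges. Then the lattice map preserves every edge of $G$ and sends $h_{i+1}$ to $h_i+E_{i+1}$. The composite therefore sends $\tau h_0=h_\nu$ to $h_0+c_\gamma$.

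Write $h=h_0$ and $\varepsilon_a=\varepsilon_{\gamma,a}$. We have shown that $\tau(U^h)=U^{h+c_\gamma}$. The product rule gives
$$U^h\varepsilon_a=\varepsilon_{a+4\sigma}U^h,\qquad U^{h+c_\gamma}\varepsilon_a=q^{a+2\sigma}U^h\varepsilon_a.$$

The twist is isotopic to the identity on $S_\gamma$. By A(2), it fixes every block $\varepsilon_aW_{\lambda,w}\varepsilon_a$ pointwise. Since $N$ is odd, these blocks and $U^h$ generate $W_{\lambda,w}$.

Conjugation by $\sum_a q^{\sigma a^2/8}\varepsilon_a$ also fixes the blocks. It has the same effect as $\tau$ on $U^h$, because
$$\sigma\big((a+4\sigma)^2-a^2\big)/8=a+2\sigma.$$
This proves A(3).

### 3.4 Descent

**Lemma 3.** Let $Y\to D$ be a proper surjection of locally compact Hausdorff spaces, and let $H$ be a Lie group. Let $P\to Y$ be a principal $H$-bundle with a continuous descent datum, that is, transitive identifications $P_y\cong P_{y'}$ over $Y\times_DY$. Then the quotient $\bar P$ is a principal $H$-bundle on $D$.

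*Proof.* The equivalence relation is closed. Its projection to $P$ is a base change of $Y\to D$, so it is proper. Hence $P\to\bar P$ is proper and $\bar P$ is locally compact Hausdorff. The induced $H$-action is free and proper, with orbit space $D$. Palais's slice theorem [Pa] gives local triviality. ∎

We use Harvey's bordification $\widehat{\mathcal T}$, the universal cover of the real oriented blow-up of $\overline{\mathcal M}_{g,n}$ along its boundary (see [ACG, Chapters X and XV]). It has an equivariant map $\rho:\widehat{\mathcal T}\to\overline{\mathcal T}$.

For each curve $\gamma$, the face $\partial_\gamma=\rho^{-1}\overline{\mathcal T}(S_\gamma)$ carries a flow $R_\gamma^t$, which rotates the normal direction to the boundary divisor by $2\pi t$. This flow preserves the fibres of $\rho$. Its time-one map is the Dehn twist $\tau_\gamma$, and its orbit space is $\widehat{\mathcal T}(S_\gamma)$. The flows commute on intersections of faces.

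Write the eigenvalues in A(3) for $\tau_\gamma$ as $e^{2\pi i\eta_a}$, with $\eta_a\in[0,1)$. Lift the flow to $\rho^*\bar A_{S,w}$ by
$$(y,\xi)\longmapsto\Big(R^t_\gamma y,\ \operatorname{Ad}\Big(\sum_ae^{2\pi it\eta_a}\varepsilon_{\gamma,a}\Big)\xi\Big).$$
These lifts are continuous on the closed faces, commute with one another, and are permuted by $\Gamma$. By A(3), their time-one maps are exactly the actions of the twists.

Let $D$ be an orbifold chart of $\overline{\mathcal M}_{g,n}$ at a curve with $l$ nodes. Its real blow-up $Y$ is the quotient of an open subset of $\widehat{\mathcal T}$ by the twist group $\mathbb Z^l$. On the quotient bundle, the lifted flows become circle actions.

The fibres of $Y\to D$ are the free orbits of the resulting tori, so we obtain a descent datum. It is continuous on each of the finitely many closed subsets of $Y\times_DY$ swept out by the torus of an intersection of faces. These subsets, including the diagonal, cover $Y\times_DY$, so the datum is continuous.

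Lemma 3, with $H=PGL_r(\mathbb C)$, gives a bundle on $D$. The construction is intrinsic, so these bundles glue over the orbifold.

Finally, over the face of a multicurve $\gamma$, all lifted flows preserve the $\varepsilon_{\gamma,a}$. The flows of the components of $\gamma$ act trivially on the diagonal blocks. For a further disjoint curve $\beta$, the identity $\theta(c_\beta)=c_\beta$ shows that its lifted flow on a block is the one defined for $S_\gamma$. Hence the isomorphisms of A(2) descend. This proves A(4). ∎

## 4. Proof of Theorem B

We realize $A_{S,w}$ as the pull-back of an algebraic bundle on a simplicial scheme with good reduction at every odd prime. Fix a torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index. By transfer, it suffices to prove the formula on $\mathcal T/\Gamma'$.

### 4.1 A poset of arc systems

A *polygon decomposition* is a system $\alpha$ of disjoint, pairwise non-isotopic essential arcs cutting $S$ into unpunctured polygons. It is a connected graph whose vertices are the punctures.

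Let $\mathcal P$ be the poset, under inclusion, of polygon decompositions whose graph is **not bipartite**. It is closed under adding arcs. The group $\Gamma'$ acts freely on it, with finitely many orbits of chains of each length.

**Lemma 4.** There is a continuous $\Gamma$-equivariant map $\mathcal T\to|\mathcal P|$.

*Proof.* The Harer–Mumford–Thurston decomposition ([H]; [ACG, Chapter XVIII]) equivariantly identifies $\mathcal T\times\mathbb R_{>0}^n$ with the space of positively weighted polygon decompositions. The second factor records the total weight at each puncture.

Fix these totals to be $(n,1,\dots,1)$. In a bipartite graph the two vertex classes have equal total weight, which is impossible here. So $\mathcal T$ maps into the union of the open simplices of the arc complex indexed by $\mathcal P$.

This union retracts equivariantly to $|\mathcal P|$: in the barycentric subdivision, discard the coordinates of vertices outside $\mathcal P$ and renormalize. ∎

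### 4.2 An arithmetic model

For odd $M\ge1$, put
$$Z^M_\lambda=\operatorname{Spec}\mathbb Z[\tfrac12][x_e^{\pm1},z_j]/(z_j^M-x^{c_j}).$$
By (F), this is the split torus with character lattice $L=\mathbb Z^\lambda+\sum_j\mathbb Z\,c_j/M$.

Again by (F), the map $z:Z^M_\lambda\to\mathbb G_m^n$ is smooth of relative dimension $2d$. Denote its relative cotangent bundle by $\Omega$. The map $z$ and the bundle $\Omega$ are obtained by base change from the case $M=1$.

Let $\alpha\in\mathcal P$, and choose a triangulation $\lambda\supset\alpha$. For a triangulated $k$-gon, the cross-ratios of the diagonals embed $\mathcal M_{0,k}$ as an open subscheme of $\mathbb G_m^{k-3}$, over $\mathbb Z$. Taking the product over the polygons of $\alpha$ gives
$$B_\alpha=\prod\mathcal M_{0,k}\subset\mathbb G_m^{\lambda\smallsetminus\alpha}.$$
Let $Z^M_\alpha\subset Z^M_\lambda$ be the preimage of $B_\alpha$.

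For a diagonal $e$, both $x_e$ and $1+x_e$ are units on $B_\alpha$. Flipping $e$ changes the coordinates on $B_\alpha$, multiplies the remaining $x_f$ by units, and fixes the $z_j$. All triangulations containing $\alpha$ are connected by such flips. So $Z^M_\alpha$ is canonically independent of $\lambda$, and $\alpha\subset\beta$ gives an open immersion $Z_\alpha^M\subset Z_\beta^M$.

**Lemma 5.** $Z_\alpha^M\cong B_\alpha\times\mathbb G_m^{|\alpha|}$.

*Proof.* It suffices to show that $\mathbb Z^{\lambda\smallsetminus\alpha}$ is saturated in $L$. Suppose $v+\sum b_jc_j/M$, with $v\in\mathbb Z^\lambda$, has zero coordinates along $\alpha$. Then $b_i+b_j\equiv0\pmod M$ for every arc of $\alpha$ with ends $i,j$.

The graph is connected and has an odd cycle, and $M$ is odd. Hence all $b_j\equiv0\pmod M$, and the vector lies in $\mathbb Z^{\lambda\smallsetminus\alpha}$. ∎

Define a simplicial scheme by
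$$Z^M_\nu=\Big(\coprod_{\alpha_0\subseteq\dots\subseteq\alpha_\nu}Z^M_{\alpha_0}\Big)\Big/\Gamma'.$$
Since $\Gamma'$ permutes the summands freely, each term is a finite disjoint union of the schemes in Lemma 5.

We use étale cohomology with $\mathbb Q_2$-coefficients. Vector bundles on simplicial schemes have Chern classes, defined by the projective bundle formula. They are functorial, obey the splitting principle, and agree over $\mathbb C$ with topological Chern classes. For cohomology of simplicial schemes and the spectral sequence
$$E_1^{\nu,i}=H^i(Z_\nu)\Rightarrow H^{\nu+i}(Z_\bullet),\tag{5}$$
see [D] and [Fr].

**Lemma 6.**

(a) Let $\mathcal O\subset\overline{\mathbb Q}$ be the strict henselization of a ring of integers at a prime over an odd $p$, with residue field $\mathbb F=\overline{\mathbb F}_p$. Then restriction gives isomorphisms
$$H^*(Z^M_{\bullet,\mathbb F})\xleftarrow{\ \sim\ }H^*(Z^M_{\bullet,\mathcal O})\xrightarrow{\ \sim\ }H^*(Z^M_{\bullet,\mathbb C}).$$

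(b) A class in $H^{2k}(Z^M_{\bullet,\overline{\mathbb Q}},\mathbb Q_2(k))$ fixed by an open subgroup of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ is fixed by the whole group.

*Proof.* (a) By Lemma 5, $Z^M_\alpha$ is the complement of a relative normal crossings divisor in the smooth proper scheme $\prod\overline{\mathcal M}_{0,k}\times(\mathbb P^1)^{|\alpha|}$. This holds even at primes dividing $M$.

For such a complement, the higher direct images of $\mathbb Z/2^j$ are finite, locally constant and compatible with base change (SGA 4½, *Théorèmes de finitude*, Appendice). This proves (a) termwise with finite coefficients. Apply (5) and pass to the limit.

(b) Each $Z_\alpha^M$ is the complement of a hyperplane arrangement defined over $\mathbb Q$. By Brieskorn's theorem, its cohomology is generated by the degree-one classes of the defining equations. So its $H^i$ is a sum of copies of $\mathbb Q_2(-i)$.

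By (5), the group in (b) has a filtration whose $i$-th graded piece is a sum of copies of $\mathbb Q_2(k-i)$. An open normal subgroup has no nonzero invariants in this piece unless $i=k$. Its invariants therefore embed equivariantly in the piece $i=k$, on which the whole Galois group acts trivially. ∎

Now regard $\mathcal X_\lambda^q$ as an algebra over $\mathbb Z[\frac12,q]$. Through $x^v=X^{Nv}$ and $z_j=X^{c_j}$, it is a free module of rank $N^{2d}$ over the coordinate ring of $Z^N_\lambda$.

On $Z_\alpha^N$, formula (2) is an isomorphism for each flip of a diagonal, because $1+x_e$ is a unit. The cocycle identities hold over this ring, since they hold after embedding in the complex division algebras.

We obtain a locally free sheaf of algebras $\mathcal A_q$ on $Z^N_\bullet$, defined over $\mathbb Z[\frac12,q]$. By (F), its geometric fibres in characteristic zero are matrix algebras.

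### 4.3 The Frobenius computation

For a vector bundle $\Omega$ with Chern roots $y_i$, put
$$b_N(\Omega)=\prod_i\frac{e^{y_i}-1}{e^{y_i/N}-1}.$$

**Proposition 7.** As a vector bundle on $Z^N_{\bullet,\mathbb C}$, the sheaf $\mathcal A_q$ has $\operatorname{ch}(\mathcal A_q)=b_N(\Omega)$.

*Proof.* We use induction on odd $N$, for all primitive roots at once. For $N=1$ the bundle is trivial of rank one.

Write $N=QM$, where $Q>1$ is a power of a prime $p$ and $p\nmid M$. Write $q=q'q''$, with $q'$ of order $M$ and $q''$ of order $Q$. Choose $\mathcal O\ni q$ as in Lemma 6(a). That lemma transfers the induction hypothesis for $\mathcal A_{q'}$ to $\mathbb F$, and shows that it suffices to prove the assertion for $\mathcal A_q$ over $\mathbb F$.

In $\mathbb F$ we have $q''=1$. So the algebras $\mathcal X^q_\lambda$ and $\mathcal X^{q'}_\lambda$ coincide, as do their flips. Only the chosen central subrings differ. Their inclusion is the morphism
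$$\pi:Z^M_{\bullet,\mathbb F}\to Z^N_{\bullet,\mathbb F},\qquad\pi^*x_e=x_e^Q,\quad\pi^*z_j=z_j.$$
This formula respects the open sets and coordinate changes, since these are defined over $\mathbb F_p$ in the variables $x$ alone. Thus
$$\mathcal A_q=\pi_*\mathcal A_{q'}.$$

The morphism $\pi$ is the relative $Q$-th power Frobenius of the smooth map $z$. In particular it is a universal homeomorphism, so $\pi^*$ is an isomorphism on étale cohomology.

Let $I$ be the ideal of the diagonal in $Z^M\times_{Z^N}Z^M$. In étale coordinates relative to $z$, the structure sheaf of this product is
$$\mathcal O_{Z^M}[\xi_1,\dots,\xi_{2d}]/(\xi_1^Q,\dots,\xi_{2d}^Q),\qquad I=(\xi_1,\dots,\xi_{2d}).$$
For a vector bundle $\mathcal E$, the powers of $I$ therefore filter $\pi^*\pi_*\mathcal E$ with associated graded
$$\mathcal E\otimes\operatorname{Sym}(\Omega)/(\xi^Q:\xi\in\Omega).$$
This filtration is canonical, so it is a filtration of simplicial bundles.

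Let $y_i$ be the Chern roots of $\Omega$ on $Z^M_\bullet$. The splitting principle and the induction hypothesis give
$$\pi^*\operatorname{ch}(\mathcal A_q)=b_M(\Omega)\prod_i\big(1+e^{y_i}+\dots+e^{(Q-1)y_i}\big)=\prod_i\frac{e^{Qy_i}-1}{e^{y_i/M}-1}.$$

On both simplicial schemes, $\Omega$ is pulled back from $Z^1_\bullet$ over $\mathbb F_p$, and $\pi$ covers the $Q$-th power Frobenius of $Z^1_\bullet$. Frobenius pull-back raises line bundles to the $Q$-th power, so $\pi^*\Omega$ has Chern roots $Qy_i$. The last product is therefore $\pi^*b_N(\Omega)$. Since $\pi^*$ is injective, the proposition follows. ∎

### 4.4 The odd classes

For every bundle of matrix algebras,
$$\operatorname{ch}(A)=\widetilde{\operatorname{ch}}(A)\,\widetilde{\operatorname{ch}}(A^{\rm op}).$$
Indeed, this is clear for $A=\operatorname{End}E$, and $H^*(BPGL_r;\mathbb Q)$ injects into $H^*(BGL_r;\mathbb Q)$. The two factors differ by the signs of their odd components.

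**Lemma 8.** On $Z^N_{\bullet,\mathbb C}$ we have $\widetilde{\operatorname{ch}}(\mathcal A_q)=\widetilde{\operatorname{ch}}(\mathcal A_q^{\rm op})$.

*Proof.* The map $X^v\mapsto X^v$ is an anti-isomorphism $\mathcal X_\lambda^q\to\mathcal X_\lambda^{q^{-1}}$ fixing the $x_e$ and $z_j$. It commutes with (2), because $P_k(q;q^{-2k}X)=P_k(q^{-1};X)$. Hence $\mathcal A_q^{\rm op}\cong\mathcal A_{q^{-1}}$.

The vector bundle $V(\mathcal A_q)$ is defined over $\mathbb Q(q)$, by étale descent. So its Chern classes are fixed by an open Galois subgroup. By Lemma 6(b), they are fixed by the whole Galois group.

A Galois automorphism with $q\mapsto q^{-1}$ carries these classes to those of $V(\mathcal A_{q^{-1}})$. The two bundles therefore have the same Chern character. ∎

Proposition 7 and Lemma 8 give
$$\widetilde{\operatorname{ch}}(\mathcal A_q)^2=b_N(\Omega).\tag{6}$$

### 4.5 Return to moduli space

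Positive shear coordinates place the vertices of each polygon at distinct points of the circle. Hence $m\mapsto(x(m),\,z_j=q^{w_j})$ defines maps $\mathcal T\to Z_\alpha^N(\mathbb C)$. They are compatible with inclusions and with $\Gamma$, so they give a map
$$(\mathcal T\times|\mathcal P|)/\Gamma'\longrightarrow|Z_\bullet^N(\mathbb C)|.$$

Under this map, $\mathcal A_q$ pulls back to $A_{S,w}$ by construction. The bundle $\Omega$ pulls back to $T^*\mathcal T\otimes_{\mathbb R}\mathbb C$: both are generated by the $d\log x_e$, subject to $d\log x^{c_j}=0$, with the same transition maps.

By Lemma 4, the projection $(\mathcal T\times|\mathcal P|)/\Gamma'\to\mathcal T/\Gamma'$ has a section. So (6) holds on $\mathcal T/\Gamma'$, with $\mathbb Q_2$-coefficients and hence rationally.

There the Chern roots of $\Omega$ are $\pm u_1,\dots,\pm u_d$. Thus
$$\widetilde{\operatorname{ch}}(A_{S,w})^2=\prod_i\left(\frac{\sinh(u_i/2)}{\sinh(u_i/2N)}\right)^2.$$
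The square root with constant term $N^d$ is unique. This proves the first equality of Theorem B.

For the second, let $\varpi$ be the universal curve over $\mathcal M_{g,n}$. Let $K=c_1(\omega_\varpi)$, and let $D$ be the divisor of marked points. The cotangent bundle of $\mathcal M_{g,n}$ is $\varpi_*\omega_\varpi^2(D)$, and the higher direct image vanishes. By Grothendieck–Riemann–Roch, its Chern character is
$$\varpi_*\Big(\frac{Ke^{2K}}{e^K-1}\Big)+\sum_je^{\psi_j}.$$

We have $Ke^{2K}/(e^K-1)=Ke^K+K/(1-e^{-K})$, and the last summand has no odd terms beyond $K/2$. Hence for $k\ge1$,
$$\sum_iu_i^{2k}=\varpi_*K^{2k+1}+\sum_j\psi_j^{2k}=\varpi_*(K+D)^{2k+1}=\kappa_{2k}.$$
The expansion
$$\log\frac{\sinh(u/2)}{u/2}=\sum_{k\ge1}\frac{B_{2k}}{2k\,(2k)!}u^{2k}$$
completes the proof. ∎

## 5. Proof of Theorem C

We may assume $\Gamma'$ is torsion-free. By Theorem B, the vector bundle underlying $A_{S,w}$ satisfies
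$$\operatorname{ch}_2(A_{S,w})=\frac{N^{2d}(1-N^{-2})}{12}\,\kappa_2.$$
Flat complex vector bundles have vanishing rational Chern classes in positive degree. By transfer, it therefore suffices to show that $\kappa_2\neq0$ in $H^4(\mathcal M_{g,n};\mathbb Q)$ for $g\ge3$ and $n\ge1$. We use a test class of the kind used by Buryak–Shadrin–Zvonkine.

For $g\ge3$, the Satake compactification provides a non-isotrivial family of smooth genus $g$ curves over a smooth projective curve $B$. Let
$$Y_n=B\times_{\overline{\mathcal M}_g}\overline{\mathcal M}_{g,n}.$$
This is smooth and projective of dimension $n+1$. Its boundary divisors are
$$D_J\cong Y_{n-|J|+1}\times\overline{\mathcal M}_{0,|J|+1},\qquad J\subset\{1,\dots,n\},\ |J|\ge2.$$

The class $\eta=\psi_2\cdots\psi_n$ vanishes on every $D_J$. Indeed, at least $|J|-1$ of its factors come from the second factor of $D_J$, which has dimension $|J|-2$.

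Suppose $\kappa_2$ vanishes on $\mathcal M_{g,n}$. By [D, 8.2.8], a class on $Y_n$ that vanishes off the $D_J$ is a sum of Gysin images from them. It follows that $\int_{Y_n}\kappa_2\eta=0$.

On the other hand, the dilaton and string equations give
$$\int_{Y_n}\kappa_2\,\eta=\int_{Y_{n+1}}\psi_2\cdots\psi_n\psi_{n+1}^3=\prod_{j=2}^n(2g-2+j)\int_{Y_1}\psi_1^2.$$
The last integral is the self-intersection of the relative dualizing sheaf of a non-isotrivial family. It is positive by Arakelov's theorem. This contradiction proves the theorem. ∎

## 6. Proof of Theorem D

Let $\varphi\in\Gamma$ be pseudo-Anosov, with mapping torus $M_\varphi$. Restrict its hyperbolic holonomy to $\pi_1S$, and frame the punctures by their parabolic fixed points.

As in [BL], this gives nonzero complex shear coordinates $x$ for every triangulation. They are algebraic, are fixed by $\varphi$, and lie on $Y=\{x^{c_j}=1\text{ for all }j\}$.

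Through (2), $\varphi$ acts on the matrix algebra
$$A_x=\mathcal X_\lambda^q/(X^{Ne}-x_e,\ X^{c_j}-q^{w_j}).$$
The intertwiner $\Lambda$ is the matrix, unique up to scale, that implements this automorphism. The trace of the automorphism is $\operatorname{Tr}\Lambda\operatorname{Tr}\Lambda^{-1}$. Put
$$\delta=\det(1-d\varphi\mid T_xY).$$

**Step 1: $\delta\neq0$.** By Fock–Goncharov [FG], shear coordinates parametrize generic framed $PGL_2$-local systems. So a vector in $T_xY$ fixed by $d\varphi$ gives a $\varphi$-invariant framed local system over $\mathbb C[\epsilon]/(\epsilon^2)$. This extends to $M_\varphi$ and defines a class in $H^1(M_\varphi;\mathrm{Ad})$.

Each puncture loop fixes its framing point with multiplier exactly $1$. Its holonomy is therefore still conjugate to $t\mapsto t+1$, so the class restricts to zero on that loop.

Infinitesimal rigidity [Po] says that restriction of $H^1(M_\varphi;\mathrm{Ad})$ to one essential peripheral curve in each cusp is injective. Hence the local system is undeformed.

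The framing is undeformed too. A first-order displacement of a parabolic fixed point changes its multiplier to first order, and the multipliers are all $1$. So the vector is zero.

**Step 2: a congruence.** Fix a sequence of flips from $\lambda$ to $\varphi\lambda$. For all large $p$, the following algebraic numbers are units at every place above $p$: all coordinates along the sequence, the numbers $1+x_e$ for the flipped edges, and $\delta$.

Let $N$ be a power of such a $p$. The algebra $A_x$ and its automorphism are then defined over the valuation ring of any such place, and $A_x$ is free of rank $N^{2d}$.

In the residue field, $q=1$. Let $\xi$ be the unique coordinatewise $N$-th root of the reduction of $x$. Then $A_x$ reduces to
$$\mathcal O_{Y,\xi}/(f^N:f\in\mathfrak m_\xi),$$
and $\varphi$ acts through its classical coordinate change.

The point $\xi$ is smooth on $Y$, by (F). Let $t_1,\dots,t_{2d}$ be the eigenvalues of $d\varphi$ there. Filtering by powers of $\mathfrak m_\xi$, the trace of $\varphi$ is
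$$\prod_i(1+t_i+\dots+t_i^{N-1})=\prod_i(1-t_i)^{N-1}.$$
The classical map is defined over $\mathbb F_p$, so $\prod_i(1-t_i)^N$ is the reduction of $\delta$. Therefore
$$\big(\operatorname{Tr}\Lambda\cdot\operatorname{Tr}\Lambda^{-1}\big)^N\equiv\delta^{\,N-1}$$
at every place above $p$. The right side is a unit, so $\operatorname{Tr}\Lambda\ne0$. ∎

This congruence is in the spirit of H. Murakami's congruences for Witten–Reshetikhin–Turaev invariants, and of the Frobenius gluing in the Habiro ring of Garoufalidis–Scholze–Wheeler–Zagier. It gives no growth rate, so it does not prove the volume conjecture.
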